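\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\e}{\mathbf e}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bc}{\mathbf c}
\newcommand{\ff}{\mathbf f}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Dynamical hybrid stars]{Dynamical hybrid stars: phase boundaries with\\ sign-changing mass flux}
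\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local existence, uniqueness and Cauchy stability for irrotational solutions of the Einstein--Euler equations with first-order phase transitions and a liquid surface. No symmetry is assumed. The same results hold for relativistic and Newtonian fluids on a fixed background. Earlier existence theorems for subsonic phase boundaries without surface tension need a non-zero mass flux, which excludes every equilibrium. Here the flux may have an arbitrary zero set, and a Taylor sign condition is imposed only where the flux and its derivative along the flow both vanish. The proof rests on an energy estimate for wave equations with acoustic transmission conditions whose surface waves are weakly hyperbolic.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Einstein--Euler equations with a phase transition}
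A self-gravitating perfect fluid obeys
\begin{equation}\label{EE}
G_{\mu\nu}=8\pi T_{\mu\nu},\qquad \nabla_\mu(\varrho v^\mu)=0,\qquad
T_{\mu\nu}=\varrho\zeta v_\mu v_\nu+pg_{\mu\nu}.
\end{equation}
Here $G_{\mu\nu}$ is the Einstein tensor of a metric $g$ of signature $(-,+,+,+)$, $v$ is the four-velocity, $\varrho$ is the number density, $\zeta$ is the specific enthalpy and $p$ is the pressure. For cold matter,
\[
p=P(\zeta),\qquad \varrho=P'(\zeta)
\]
with $P$ convex. A corner of $P$ is a \emph{first-order phase transition}, at which the density jumps. A star whose central enthalpy lies above such a corner is a \emph{hybrid star}: a dense core is separated from a lighter envelope by a sharp interface. When the conversion between the phases is fast, this interface is not carried by the fluid. Matter crosses it, with a flux that we call $j$.

Our aim is to solve the Cauchy problem for such configurations when the flow is irrotational, so that $\zeta v_\mu=\p_\mu\phi$. The main result is Theorem \ref{main}. It gives existence, uniqueness in cones, and stability on finite time intervals, and it covers the Newtonian liquid--vapour problem as well. Corollary \ref{star} applies it to perturbations of static hybrid stars.

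The difficulty is that $j$ vanishes in equilibrium and changes sign when the star oscillates. Where $j\neq0$, the interface resembles a neutrally stable shock, and its surface waves have frequency comparable to $|j||\kappa|$ at wave number $\kappa$. Where $j=0$, it resembles the surface of a liquid, and the frequency is comparable to $|\kappa|^{1/2}$. The two regimes have different energies. At a generic point where $j$ changes sign, a wave passes from one to the other in a time of order $|\kappa|^{-1/2}$.

We treat both regimes at once. The linearized problem is a system of wave equations for two potentials $\psi_\pm$ and the metric, coupled to the displacement $\xi$ of the interface. If $n_\pm$ denote the co-normal derivatives of $\psi_\pm$, then the fluid part of the boundary conditions is
\begin{equation}\label{modelbc}
\psi_+-\psi_-=\beta\xi,\qquad n_++n_-=\p_t\xi,\qquad \p_t\psi_-+\beta n_++\fa\xi=0,
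\end{equation}
where $\beta$ is a non-vanishing multiple of $j$. For $\beta=0$ these are boundary conditions of acoustic type. Their energy identity leaves one uncontrolled term, $\int(\p_t\beta)\xi n_+$. We bound it by means of the adiabatic invariant of the surface waves, multiplied by a bounded weight that absorbs the jump of this invariant at each zero of $\beta$. Nothing is assumed about the number, order or geometry of these zeros.

\subsection{Comparison with existing results}
Benzoni-Gavage \cite{BG98} showed that reversible subsonic phase boundaries in Newtonian fluids are neutrally stable and carry surface waves. With a dissipative kinetic rule they become uniformly stable \cite{BG99}, and existence theorems in that case were given by Coulombel \cite{Co} and by Wang and Xin \cite{WX}. The closest earlier result is due to Coulombel and Secchi \cite{CS}, who constructed reversible phase boundaries near a planar one by Nash--Moser iteration. All of these works allow vorticity, but they require the interface to be non-characteristic, that is, $j\neq0$. We remove this requirement for potential flows, and we also include self-gravity.

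In relativity, Freist\"uhler \cite{Fr} constructed capillary profiles for planar phase boundaries, and proposed the study of their local-in-time persistence and an extension to general relativity. Christodoulou's two-phase model \cite{Ch,CL} concerns the spherically symmetric transition between dust and a stiff fluid. Hybrid stars with rapid conversion have been studied extensively at the linear level; see \cite{HZS,PFL,DKY}. We know of no earlier existence theorem for their non-linear dynamics without symmetry.

The boundary between a liquid and vacuum is well understood. See \cite{Li,Tr,Ol,MSW,GL} for fixed backgrounds and \cite{MS,HHM} for the Einstein equations. We include such boundaries in order to treat the whole star, and claim nothing new about them. Acoustic boundary conditions \cite{BR} were brought into the relativistic liquid problem by Oliynyk \cite{Ol}. The cancellation of boundary terms in Step 4 of the proof of Proposition \ref{basic} is a two-phase version of the one in his linear energy estimate.

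The equation for the surface waves has double characteristics. It is effectively hyperbolic where $\beta=0$ and $\p_t\beta\neq0$, and not where both vanish. For differential operators, the role of the lower order terms at such points was identified in \cite{IP,Ho77}, and transitions between the two types were treated under structural hypotheses in \cite{LL,Ni}. Weights that decrease rapidly across the double characteristics are a standard tool of that theory. We also use Alinhac's good unknown \cite{Al}, the Liouville--Green transformation, and the Weyl--H\"ormander calculus \cite{Ho}.

\subsection{Future directions}
Our theorem concerns piecewise smooth data that satisfy the compatibility conditions to all orders, and we do not try to minimize the number of derivatives used. We also leave open the case of vorticity at the interface. There the flow lines graze the interface where $j$ changes sign, so a different class of solutions may be needed.

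\subsection{Overview of this paper}
Section \ref{sec:flows} sets out the equations and our assumptions. In Section \ref{sec:wave}, we fix the free boundary and derive \eqref{modelbc}. The linear theory is developed in Section \ref{sec:lin} and summarized in Theorem \ref{linthm}. Section \ref{sec:main} contains the statement and proof of the main result. The appendices collect calculus inequalities, facts about symbols, and an iteration lemma.

\section{Potential flows with phase boundaries}\label{sec:flows}

\subsection{Field equations}
A \emph{phase} is a smooth function $P$ on an open interval with $P'>0$ and $P''>0$. In that phase, $p=P(\zeta)$ and $\varrho=P'(\zeta)$. Vacuum counts as a further phase, with $P=0$ and no potential $\phi$. We use coordinates $(x^\mu)$ on $\R^4$, with $t=x^0$, and consider three problems.
\begin{enumerate}
\item[(E)] The Einstein--Euler equations \eqref{EE}, with
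\[
\zeta=\sqrt{-g(\nabla\phi,\nabla\phi)}>0,\qquad v=\nabla\phi/\zeta,\qquad \upsilon:=\zeta/\varrho .
\]
The sound speed $c$ is given by $c^2=P'/(\zeta P'')$, and we assume that $c\le1$.
\item[(R)] The same fluid on a prescribed smooth Lorentzian metric.
\item[(N)] The Newtonian fluid in a prescribed smooth potential $\Phi$, with
\[
\zeta=-\p_t\phi-\tfrac12|\nabla\phi|^2-\Phi,\quad v=(1,\nabla\phi),\quad \upsilon:=1/\varrho,\quad c^2=P'/P'',\quad |g|:=1 .
\]
\end{enumerate}
In each case, the Euler equations reduce to
\begin{equation}\label{cont}
\p_\mu\cJ^\mu=0,\qquad \cJ^\mu=\sqrt{|g|}\,\varrho v^\mu=\frac{\p L}{\p(\p_\mu\phi)},\qquad L=-\sqrt{|g|}\,p .
\end{equation}
The Hessian of $L$ with respect to $\p\phi$ is a positive multiple of
\begin{equation}\label{acmet}
g^{\mu\nu}+(1-c^{-2})v^\mu v^\nu,\qquad\text{or, in (N), of}\qquad \operatorname{diag}(0,1,1,1)-c^{-2}v^\mu v^\nu .
\end{equation}

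We solve (E) in wave coordinates, that is, with $\mathcal H_\nu:=g_{\nu\mu}g^{\alpha\lambda}\Gamma^\mu_{\alpha\lambda}=0$. To do so, we replace the Einstein equations by the \emph{reduced equations}
\begin{equation}\label{red}
G_{\mu\nu}-8\pi T_{\mu\nu}=\nabla_{(\mu}\mathcal H_{\nu)}-\tfrac12g_{\mu\nu}\nabla^\alpha\mathcal H_\alpha .
\end{equation}
As is well known, these can be written as $\p_\alpha(g^{\alpha\lambda}\p_\lambda g_{\mu\nu})=\mathcal R_{\mu\nu}(g,\p g,\p\phi)$. We set $u=(\phi,g_{\mu\nu})$ in (E), and $u=\phi$ in (R) and (N).

\subsection{Jump conditions}
The phases are separated by a smooth, relatively closed hypersurface $\Sigma$, which is timelike in (E) and (R) and transverse to the slices $\{t=\mathrm{const}\}$ in (N). The field $u$ is smooth up to $\Sigma$ from either side. Let $N$ be the unit normal pointing from the side $-$ to the side $+$, and write $[f]=f_+-f_-$. In (N), $N$ is the Euclidean normal within a time slice.

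The flux is $j=\varrho\,g(v,N)$ in (E) and (R). In (N), it is $\varrho$ times the normal velocity of the fluid relative to $\Sigma$. Between two fluid phases we require
\begin{equation}\label{jump}
[\phi]=0,\qquad [j]=0,\qquad [p+j^2\upsilon]=0 .
\end{equation}
At a vacuum boundary, where $+$ is the vacuum side, we require $j=p=0$. In (E), we also require $g\in C^1$. It follows from $[\phi]=[j]=0$ that
\begin{equation}\label{decomp}
\varrho_\pm v_\pm=\upsilon_\pm^{-1}w+jN,\qquad [N\phi]=j[\upsilon],
\end{equation}
for a vector field $w$ that is tangent to $\Sigma$ and is the same on both sides. Since
\[
T_{\mu\nu}N^\mu=jw_\nu+(p+j^2\upsilon)N_\nu ,
\]
particle number and energy-momentum are conserved across $\Sigma$. In (N), the conditions \eqref{jump} conserve mass, momentum and energy, and so describe the reversible phase boundaries of \cite{BG98}.

\subsection{Solution assumptions}
A solution is \emph{admissible} if the following hold.
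\begin{enumerate}
\item[(A.1)] In (E) and (R), $g^{00}<0$ and $v^0>0$.
\item[(A.2)] On $\Sigma$, $\upsilon_-<\upsilon_+$. In vacuum we put $\upsilon_+=\infty$.
\item[(A.3)] The flow relative to $\Sigma$ is subsonic on each fluid side. That is, $j^2<c^2(j^2+\varrho^2)$ in (E) and (R), and $j^2<c^2\varrho^2$ in (N).
\item[(A.4)] The \emph{Taylor sign condition} $Np_-<0$ holds at those points of $\Sigma$ where $j=0$ and $w(j)=0$.
\end{enumerate}

\begin{rem}
These conditions are open. At a vacuum boundary, (A.4) is the usual Taylor condition. At a phase boundary, it asks for nothing where $j\ne0$ or where $j$ changes sign transversally. In particular, it holds whatever the zero set of $j$ if the pressure increases into the denser phase.
\end{rem}

\subsection{Initial data}\label{sec:data}
Initial data on an open set $\mathcal O\subset\R^3$ consist of a smooth, relatively closed surface $\Sigma_0$, a phase for each component of $\mathcal O\setminus\Sigma_0$, and piecewise smooth values of $(u,\p_tu)$. A \emph{formal solution} is a piecewise smooth configuration that satisfies \eqref{cont}, the jump conditions and, in (E), \eqref{red} to infinite order at $t=0$. The data are \emph{admissible} if
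\begin{enumerate}[(i)]
\item near each point, they are the data of a formal solution that satisfies (A.1)--(A.4) at $t=0$, and
\item in (E), they satisfy the Einstein constraints and $\mathcal H_\nu=0$.
\end{enumerate}
Condition (i) includes the usual compatibility conditions at $\Sigma_0$.

\section{A wave formulation on a fixed domain}\label{sec:wave}

\subsection{Fixing the boundary}
From now on, the components $g_{\mu\nu}$ are treated as scalars. We may then use arbitrary local coordinates $(t,y^1,y^2,x^3)$ near a point of $\Sigma$, provided that $L$ and the equations are transformed as densities. We choose them so that $\Sigma$ is a graph $x^3=\eta(t,y)$, with the side $+$ above it. On each side, the equations take the form
\[
\p_\mu\cY^\mu(x,u,\p u)=\mathcal R(x,u,\p u).
\]
Let $\e=(1,0,\dots,0)$ select the fluid component. Then $\e\cdot\cY^\mu=\cJ^\mu$ and $\e\cdot\mathcal R=0$.

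We pass to the coordinates $(t,y,z)$ with $z=x^3-\eta(t,y)$. The indices $a,b$ run over $0,1,2$, and $\bp_a=\p_a+(\p_a\eta)\p_3$ denotes differentiation at fixed $z$. With $\theta=dx^3-d\eta$,
\begin{equation}\label{div}
\p_\mu\cY^\mu=\bp_a\cY^a+\theta_\mu\p_3\cY^\mu .
\end{equation}
The unknown is now $\bu=(u_+,u_-,\eta)$, where $u_\pm$ is defined for $\pm z\ge0$. Set $\mathsf j_\pm=\cJ_\pm^\mu\theta_\mu$. The reduced problem is $\cF(\bu)=0$, where $\cF=(E_\pm,G_1,G_2,G_3)$ and
\begin{gather*}
E_\pm=\mathcal R_\pm-\p_\mu\cY^\mu_\pm,\\
G_1=[u],\qquad G_2=-[\cY^\mu\theta_\mu],\qquad G_3=\mathsf j_+[\p_3\phi]-[L].
\end{gather*}
Indeed, if $[\phi]=0$, then $[d\phi]=[\p_3\phi]\theta$, and so $\mathsf j_+[\p_3\phi]=\sqrt{|g|}\,j^2[\upsilon]$ by \eqref{decomp}.

Three boundary quantities will be important:
\begin{gather}
\beta=-[\p_3\phi],\qquad V=\cJ_--\cJ_+,\notag\\
\fa=\mathsf j_+[\p_3^2\phi]-[\p_3L]+\beta\,\bp_a\cJ_+^a-\cJ_+^a\bp_a\beta .\label{adef}
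\end{gather}
Here $\p_3L$ is the total derivative. We adopt the following \emph{vacuum convention}. At a vacuum boundary, the fluid components of $u_+$, $E_+$ and $G_1$ are omitted, and we set $\cJ_+=0$, $L_+=0$ and $\beta=0$.

\begin{rem}\label{jets}
The equation $\e\cdot G_2=0$ reads $V^\mu\theta_\mu=0$. We show below that $V^0>0$, so this equation can be solved for $\p_t\eta$. The equations $E_\pm=0$ can be solved for $\p_t^2u_\pm$. Hence the Taylor coefficients of a formal solution at $t=0$ are determined by the data, and depend continuously on them in $C^\infty$.
\end{rem}

\subsection{Linearized boundary conditions}
For a variation $\dot\bu=(\dot u_\pm,\xi)$, we introduce the good unknown \cite{Al}
\[
U_\pm=\dot u_\pm-\xi\,\p_3u_\pm,\qquad \psi_\pm=\e\cdot U_\pm .
\]
By the chain rule, the variation of a differential expression $K$ in $u$ is $K'U+\xi\p_3K$, where $K'$ is its linearization in the original coordinates. Define
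\[
\mathcal L_\pm U=\mathcal R_\pm'U-\p_\mu(\cY_\pm'^{\mu}U),\qquad n_\pm=\mp\theta_\mu\cY_\pm'^{\mu}U_\pm|_{z=0},\qquad q_\pm=\e\cdot n_\pm,
\]
with $q_+=0$ at a vacuum boundary. Let $\fb=-[\p L/\p u]$ and $\fb'=-[\mathcal R]$. Both have vanishing fluid component. We write $\mathbb L(U,\xi)=\ff=(F_\pm,f_1,f_2,f_3)$ for the system
\begin{align}
\mathcal L_\pm U_\pm&=F_\pm,\label{L0}\\
U_+-U_--\beta\xi\,\e&=f_1,\label{L1}\\
n_++n_--\bp_a(V^a\xi)\,\e+\xi\fb'&=f_2,\label{L2}\\
V^a\bp_a\psi_-+\beta q_++\fa\xi+\fb\cdot U_-&=f_3 .\label{L3}
\end{align}

\begin{lem}\label{linearize}
Suppose that $\theta$ is not null for $g_-$ in the case (E). Then
\[
D\cF(\bu)\dot\bu=\mathbb T\,\mathbb L(U,\xi)+\mathcal Q,
\]
where $\mathbb T$ is the invertible operator that replaces $f_3$ by
\[
f_3-\cJ_+^a\bp_a(\e\cdot f_1)-(\p L/\p u)_+\cdot f_1
\]
and leaves the other components unchanged. The term $\mathcal Q$ is a bilinear differential expression in $\cF(\bu)$ and $\dot\bu$, of order at most two in each.
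\end{lem}

\begin{proof}
We write $\equiv$ for equality modulo terms of the type $\mathcal Q$. The jumps $[\p_\mu g]$, and hence the metric components of $[\cY^a]$, are linear combinations of $G_1$, $\bp_aG_1$ and $G_2$. Thus
\[
\dot E_\pm=\mathcal L_\pm U_\pm+\xi\p_3E_\pm\equiv F_\pm,\qquad \dot G_1=[U]+\xi[\p_3u]\equiv f_1 .
\]
By \eqref{div}, the variation of $\cY^\mu_\pm\theta_\mu$ is
\begin{equation}\label{fluxvar}
\mp n_\pm+\xi\,\theta_\mu\p_3\cY_\pm^\mu-\cY_\pm^a\bp_a\xi=\mp n_\pm-\bp_a(\cY_\pm^a\xi)+\xi(\mathcal R_\pm-E_\pm).
\end{equation}
This gives $\dot G_2\equiv f_2$.

Next, $\cJ^\mu\p_\mu\psi=\cJ^a\bp_a\psi+\mathsf j\,\p_3\psi$. Using \eqref{fluxvar} for $\mathsf j_+$, we find that
\begin{align*}
\dot G_3\equiv{}&\beta q_++\beta\,\bp_a(\cJ_+^a\xi)+\mathsf j_+[\p_3\psi+\xi\p_3^2\phi]\\
&-\bigl[\cJ^a\bp_a\psi+\mathsf j\,\p_3\psi+(\p L/\p u)\cdot U+\xi\p_3L\bigr].
\end{align*}
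The terms containing $\p_3\psi_\pm$ add up to $-[\mathsf j]\p_3\psi_-\equiv0$. Moreover,
\[
-[\cJ^a\bp_a\psi]=V^a\bp_a\psi_--\cJ_+^a\bp_a(\beta\xi+\e\cdot f_1).
\]
The terms containing $\bp_a\xi$ therefore cancel, and the coefficient of $\xi$ is \eqref{adef}. Writing $U_+$ in terms of $U_-$ and $f_1$ in the remaining term completes the proof.
\end{proof}

\subsection{Coefficient structure}
Reflecting $z$ on the side $-$, we regard both $U_+$ and $U_-$ as functions on $\{z\ge0\}$. In the coordinates $(t,y,z)$, with the index $3$ now referring to $z$,
\begin{equation}\label{Lform}
\begin{gathered}
\mathcal L_\pm U=-\p_\mu(A_\pm^{\mu\nu}\p_\nu U+B_\pm^\mu U)+C_\pm^\mu\p_\mu U+D_\pm U,\\
n_\pm=-(A_\pm^{3\nu}\p_\nu U_\pm+B_\pm^3U_\pm)|_{z=0}.
\end{gathered}
\end{equation}
The matrices $A_\pm^{\mu\nu}=A_\pm^{\nu\mu}$ are diagonal. Each diagonal entry is a positive multiple of \eqref{acmet} or of the inverse metric. We denote the collection of coefficients $A_\pm,B_\pm,C_\pm,D_\pm,V^a,\beta,\fa,\fb,\fb'$ by $\bc=\bc(\bu)$. They are smooth functions of the coordinates and of the derivatives of $\bu$ of order at most two.

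\begin{lem}\label{structure}
At a point of $\Sigma$ of an admissible solution, or of $\Sigma_0$ of an admissible formal solution, the following hold.
\begin{enumerate}[(i)]
\item $V^0>0$ and $A_\pm^{00}<0$. Moreover, $A_\pm^{\mu\nu}\Xi_\mu\Xi_\nu>0$ for every covector $\Xi\neq0$ with $V^a\Xi_a=0$.
\item If $\beta=0$ and $V^a\bp_a\beta=0$, then $\fa>0$.
\end{enumerate}
This remains true if $t$ is replaced by any function whose differential is positive on future-directed light rays, or in (N) on future-directed sound rays.
\end{lem}

\begin{proof}
By \eqref{decomp} and (A.2), $V$ is a positive multiple of $w$, and in particular is tangent to $\Sigma$. In (E) and (R), $w$ is future-directed timelike, which proves the last claim of (i) for the metric components. Suppose that $\Xi(w)=0$. Let $\Xi_N=\Xi(N)$, and let $\Xi'$ be the spatial part of $\Xi$ orthogonal to $N$ in the rest frame of $w$. Then $\Xi(v)=\Xi_Nj/\varrho$, and \eqref{acmet} evaluated on $\Xi$ equals
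\[
|\Xi'|^2+\Xi_N^2\bigl(1-(c^{-2}-1)j^2/\varrho^2\bigr),\quad\text{or in (N)}\quad |\Xi'|^2+\Xi_N^2\bigl(1-j^2/(c\varrho)^2\bigr).
\]
This is positive by (A.3). Thus $w$ lies inside each sound cone. Since the sound cones lie within the light cone, the signs of $V^0$ and $A^{00}_\pm$ follow.

For (ii), note first that $\beta$ is a non-vanishing multiple of $j$ at a phase boundary. So $j=w(j)=0$ at the point in question, and $\cJ_+$ is parallel to $V$ there. Hence
\[
\fa=-[\p_3L]=\sqrt{|g|}\,[\p_3p].
\]
Since $[p]=-j^2[\upsilon]$ vanishes to second order, this is a positive multiple of $[Np]$. At a vacuum boundary we are done, by (A.4).

At a phase boundary, $\zeta_+=\zeta_-$ and $v_+=v_-$ at the point, and $v_\pm$ is parallel to $w$. Differentiating $[\nabla\phi]=j[\upsilon]N$ along $w$ shows that $[v^\mu\nabla_\mu\nabla\phi]=0$. This says that $[\nabla\zeta]=0$. Therefore $[Np]=(\varrho_+-\varrho_-)N\zeta_-$, which is positive by (A.2) and (A.4).
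\end{proof}

\section{Linear wave equations}\label{sec:lin}

\subsection{Preliminaries}
In this section, $x=(t,y)\in\R^3$, $\R^4_+=\{(x,z):z>0\}$, and we write $\p_a$ for $\bp_a$. The variable dual to $x$ is $\Xi=(\tau,\kappa)$. For a parameter $\gamma\ge1$, we set
\[
k=(\gamma^2+|\Xi|^2)^{1/2},\qquad \Lambda=k(D),\qquad \p_\gamma=\p_t+\gamma .
\]
The symbol $\p^\gamma_\mu$ stands for $\p_\gamma$ if $\mu=0$ and for $\p_\mu$ otherwise. We use the norms
\[
|f|_s=\|\Lambda^sf\|_{L^2(\R^3)},\qquad \|U\|=\|U\|_{L^2(\R^4_+)},\qquad \|U\|_1=\|\Lambda U\|+\|\p_zU\|,
\]
summed over components and over $\pm$. The inner product of $L^2(\R^3)$ is $\ip\cdot\cdot$. We denote by $S^m$ the class of symbols with $|\p_x^\alpha\p_\Xi^{\alpha'}\mathsf s|\lesssim k^{m-|\alpha'|}$ uniformly in $\gamma$, and by $\mathsf s^w$ the Weyl quantization. Constants in $\lesssim$ never depend on $\gamma$.

\subsection{A model class of linear wave equations}
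We consider the system \eqref{L0}--\eqref{L3} on $\R^4_+$, with $\mathcal L_\pm$ and $n_\pm$ given by \eqref{Lform}. The coefficients are arbitrary real smooth functions such that $A_\pm^{\mu\nu}=A_\pm^{\nu\mu}$ is diagonal and $\e\cdot\fb=\e\cdot\fb'=0$. The vacuum convention is allowed. For some $\delta>0$, we assume the following.
\begin{enumerate}
\item[(L.1)] $V^0\ge\delta$ and $A_\pm^{00}\le-\delta$. Moreover, $A_\pm^{\mu\nu}\Xi_\mu\Xi_\nu\ge\delta|\Xi|^2$ for all $\Xi\in\R^4$ with $V^a\Xi_a=0$.
\item[(L.2)] $\fa+\delta^{-1}\bigl(\beta^2+(V^a\p_a\beta)^2\bigr)\ge\delta$.
\item[(L.3)] Outside a fixed ball, $A_\pm$ and $V$ are constant, $\fa=1$, and the other coefficients vanish.
\end{enumerate}

It is convenient to straighten $V$. After a Galilean change of $y$, we may assume that $V=V^0\p_t$ outside a ball. We then use the flow of $V/V^0$ to define new coordinates $y$, and denote its Jacobian by $\mathsf d$. Multiply \eqref{L0}, \eqref{L2} and $n_\pm$ by $\mathsf d$, and divide \eqref{L3} by $V^0$. Replace $\xi$ by $\mathsf dV^0\xi$ and $\beta$ by $\beta/(\mathsf dV^0)$. The result is a system of the same form with
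\[
V=\p_t .
\]
Its coefficients are bounded together with all their derivatives, and (L.1) and (L.2) hold with a smaller $\delta$. By Appendix \ref{app:calc}, this transformation and its inverse satisfy tame estimates. We work with the straightened system unless we say otherwise. A prime on a function of $x$ denotes $\p_t$.

\subsection{Surface waves: an instructive example}
The following computation is not used in the proofs. Take a single component, let $\mathcal L_\pm$ be minus the spatial Laplacian, and let $\beta$ and $\fa$ depend on $t$ only. For a Fourier mode in $y$, we have $n_\pm=|\kappa|\psi_\pm$, and \eqref{modelbc} reduces to
\[
\xi''+\bigl(\beta^2|\kappa|^2+(2\fa-\beta')|\kappa|\bigr)\xi=0 .
\]
If $\beta=0$ and $\fa$ is a negative constant, then solutions grow like $\exp(t\sqrt{2|\fa||\kappa|})$. So a condition like (L.2) is needed.

If $\beta=t$, the frequency $\omega$ is of size $|\kappa|^{1/2}$ near $t=0$ and $|\kappa|$ near $t=1$. The energy $|\xi'|^2+\omega^2|\xi|^2$ changes by the unbounded factor $|\kappa|^{1/2}$ between these times. The quotient of the energy by $\omega$ changes only by a bounded factor. This suggests measuring $\xi$ with the weight $\omega^{1/2}$.

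\subsection{The symmetrizer}
Define
\begin{equation}\label{weights}
\varphi=(\beta^2+k^{-1})^{1/2},\qquad \omega=k\varphi,\qquad W=\operatorname{diag}(\omega^{1/2},k\omega^{-1/2}).
\end{equation}
Note that $k^{1/2}\le\omega\lesssim k$ and $\varphi^{-1}\le\omega$. For a weight $\mathsf m$, let $S(\mathsf m)$ be the class of symbols with
\[
|\p_x^\alpha\p_\Xi^{\alpha'}\mathsf s|\lesssim\mathsf m\,\varphi^{-|\alpha|}k^{-|\alpha'|}.
\]
Then $S^m\subset S(k^m)$ and $\beta\in S(\varphi)$. Appendix \ref{app:symb} shows that these classes have a symbolic calculus in which each step gains a factor $\omega^{-1}$.

Let $\lambda_\pm\in S^1$ be real symbols with $\lambda_\pm\gtrsim k$, except that $\lambda_+=0$ in the vacuum case. Put $\lambda=\lambda_++\lambda_-$ and
\begin{equation}\label{Mdef}
M=\begin{pmatrix}\beta\lambda_+&\lambda\\-\fa-\beta^2\lambda_+&-\beta\lambda_+\end{pmatrix}.
\end{equation}
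The entries of $WMW^{-1}$ belong to $S(\omega)$.

\begin{lem}\label{symm}
For large $\gamma$, there is a real symmetric matrix symbol $\mathsf H$ such that $W^{-1}\mathsf HW^{-1}$ lies in $S(1)$ and is uniformly positive definite, and
\begin{equation}\label{Hineq}
\mathsf H'+\mathsf HM+M^{\mathrm{tr}}\mathsf H\le CW^2 .
\end{equation}
\end{lem}

\begin{proof}
Set
\[
Q=\beta^2\lambda_+\lambda_-+\fa\lambda-\beta'\lambda_+,\qquad \Omega^2=Q+K\beta'^2\varphi^{-2}.
\]
We claim that $\Omega^2\gtrsim\omega^2$ if the constant $K$ is large. There is a $K_0$ such that $Q\gtrsim\omega^2$ wherever $\beta^2k\ge K_0$. This region is empty in the vacuum case. Where $\beta^2k\le K_0$, we have $\beta^2\le K_0/\gamma$. Then (L.2) and $|\beta'|\le\delta/4+\beta'^2/\delta$ give
\[
Q\ge(\delta/4-2\beta'^2/\delta)\lambda
\]
for large $\gamma$. In this region, $\varphi^{-2}\ge k/(1+K_0)$ and $\omega^2\le(1+K_0)k$. The claim follows, and so $\Omega$ is an elliptic element of $S(\omega)$.

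Regard $\Omega$ as a function of $(x,\Xi,\beta)$, counting $\beta'$, $\fa$ and $\lambda_\pm$ as part of the dependence on $x$. A derivative in $\beta$ costs a factor $\varphi^{-1}$, and a derivative in $x$ costs nothing. Hence $\sigma:=\Omega'/(2\Omega)\in S(\varphi^{-1})$ satisfies
\begin{equation}\label{sigma}
\sigma^2+|\sigma'|\lesssim\varphi^{-1}+\beta'^2\varphi^{-2}.
\end{equation}

Fix $(y,\Xi)$, and let $Z=(Z_1,Z_2)$ be a real solution of the ordinary differential equation $Z'=MZ$. Since $M^2=-(\beta^2\lambda_+\lambda_-+\fa\lambda)I$,
\[
Z_1''=-QZ_1+\beta\lambda_+'Z_1+\lambda'Z_2=-QZ_1+O(\omega^{1/2}|WZ|).
\]
Define
\[
\mathsf z_1=\Omega^{1/2}Z_1,\qquad \mathsf z_2=\Omega^{-1/2}(Z_1'+\sigma Z_1)=\Omega^{-1/2}\bigl((\beta\lambda_++\sigma)Z_1+\lambda Z_2\bigr).
\]
The map $WZ\mapsto\mathsf z$ is triangular, with entries in $S(1)$ and elliptic diagonal. Thus $|\mathsf z|$ and $|WZ|$ are comparable. Differentiating, we get
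\[
\mathsf z_1'=\Omega\mathsf z_2,\qquad
\mathsf z_2'=-\Omega\mathsf z_1+\Omega^{-1}\bigl(K\beta'^2\varphi^{-2}+\sigma'-\sigma^2\bigr)\mathsf z_1+O(|\mathsf z|).
\]
By \eqref{sigma} and $\varphi^{-1}\le\omega$,
\[
(|\mathsf z|^2)'\le C_1\Bigl(1+\frac{\beta'^2}{k\varphi^3}\Bigr)|\mathsf z|^2 .
\]
On the other hand, the function $\beta'\beta/\varphi$ belongs to $S(1)$, and
\[
\Bigl(\frac{\beta'\beta}{\varphi}\Bigr)'=\frac{\beta'^2}{k\varphi^3}+\frac{\beta''\beta}{\varphi}=\frac{\beta'^2}{k\varphi^3}+O(1).
\]
So the quadratic form
\[
Z^{\mathrm{tr}}\mathsf HZ=\exp(-C_1\beta'\beta/\varphi)\,|\mathsf z|^2
\]
has derivative at most $C|WZ|^2$ along every solution. This is \eqref{Hineq}.
\end{proof}

\subsection{The basic energy estimate}
We multiply the unknowns by $e^{-\gamma t}$, which replaces $\p_t$ by $\p_\gamma$. To prepare for higher derivatives, we treat $n_\pm$ as independent unknowns and include an operator
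\[
\mathsf R=r^a(x)\p_a\Lambda^{-2}
\]
of order $-1$. The $r^a$ are real and bounded with all derivatives, and they vanish in the vacuum case. Given real functions $U_\pm,n_\pm,\xi$ in $H^\infty$, define the source terms by
\begin{align}
-A_\pm^{\mu\nu}\p^\gamma_\mu\p^\gamma_\nu U_\pm&=F_\pm,\label{a}\\
n_\pm+A_\pm^{3\nu}\p^\gamma_\nu U_\pm&=f_0^\pm,\label{b}\\
U_+-U_--(\beta+\mathsf R)\xi\,\e&=f_1,\label{c}\\
n_++n_--\p_\gamma\xi\,\e+\xi\fb'&=f_2,\label{d}\\
\p_\gamma\psi_-+(\beta+\mathsf R)q_++\fa\xi+\fb\cdot U_-&=f_3 .\label{e}
\end{align}
Let
\begin{align*}
\cN&=\|U\|_1+|\p_zU|_{-1/2}+|n|_{-1/2}+|\xi|_0,\\
\cS&=\|F\|+|f_0|_{1/2}+|f_1|_{3/2}+|f_2|_{1/2}+|f_3|_1 .
\end{align*}

\begin{prop}\label{basic}
There are constants $C$ and $\gamma_0$, depending only on $\delta$ and on bounds for a fixed finite number of derivatives of $\bc$ and $r^a$, such that
\[
\gamma\cN\le C\cS\qquad\text{for }\gamma\ge\gamma_0 .
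\]
\end{prop}

\begin{proof}
Set $\cE=\|U\|_1+\gamma^{-1}\cS$. We take $\gamma$ large throughout.

\smallskip
\noindent\underline{Step 1: traces}.
Since $A_\pm^{33}\ge\delta$, equation \eqref{a} gives $\|\Lambda^{-1}\p_z^2U\|\lesssim\cE$. We apply the trace inequality \eqref{trace} to $U$ and to $\Lambda^{-1}\p_zU$, and then use \eqref{b} and the fluid component of \eqref{d}. This yields
\begin{equation}\label{traces}
|U|_{1/2}+|\p_zU|_{-1/2}+|n|_{-1/2}+|\p_\gamma\xi|_{-1/2}\lesssim\cE .
\end{equation}

Let $\varpi\in S^0$ be a smooth cutoff function of $(\gamma^2+\tau^2)/k^2$ that equals $1$ on $[0,\epsilon^2/4]$ and vanishes beyond $\epsilon^2$. Put $\Pi=\varpi(D)$. Since $|\gamma+i\tau|\gtrsim k$ on the support of $1-\varpi$,
\begin{equation}\label{outside}
|(1-\Pi)\xi|_{1/2}\lesssim\cE .
\end{equation}

\smallskip
\noindent\underline{Step 2: the elliptic region}.
Fix one side and one component, and suppress them from the notation. By (L.1), the spatial part of $A^{\mu\nu}$ is positive definite. For small $\epsilon$, there is therefore a real symbol $\lambda\in S^1$, depending on $z$, with $\lambda\gtrsim k$ and
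\[
\lambda^2=A^{33}A^{ab}\Xi_a\Xi_b-(A^{3a}\Xi_a)^2\quad\text{near }\operatorname{supp}\varpi .
\]
We claim that, on the boundary,
\begin{equation}\label{dtn}
|\Pi n-\lambda^w\Pi U|_{1/2}\lesssim\gamma\cE .
\end{equation}
Let $\mathsf N=A^{3\nu}\p_\nu$ and $\Upsilon=(\mathsf N+\lambda^w)\Pi U$. The operators $(\mathsf N-\lambda^w)(\mathsf N+\lambda^w)\Pi$ and $A^{33}\Pi A^{\mu\nu}\p_\mu\p_\nu$ have the same principal part. Their difference applied to $U$ is bounded in $L^2$ by a multiple of $\|U\|_1+\|\Lambda^{-1}\p_z^2U\|$. So \eqref{a} gives
\[
\|\Upsilon\|\lesssim\cE,\qquad \|(\mathsf N-\lambda^w)\Upsilon\|\lesssim\gamma\cE .
\]
The symbol of $(A^{33})^{-1}(\lambda^w-A^{3a}\p_a)$ has real part bounded below by a multiple of $k$. By G\aa rding's inequality, for some $c_0>0$,
\[
-\bigl|\Upsilon|_{z=0}\bigr|_{1/2}^2=2\operatorname{Re}\int_0^\infty\ip{\Lambda\Upsilon}{\p_z\Upsilon}\,dz\ge c_0\|\Lambda\Upsilon\|^2-C\gamma^2\cE^2 .
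\]
Also $|\Pi n+\mathsf N\Pi U|_{1/2}\lesssim\gamma\cE$ by \eqref{b} and \eqref{traces}. This proves \eqref{dtn}.

For the metric components, \eqref{c} says that $U_+-U_-=f_1$, and \eqref{d} says that $n_++n_-=f_2-\xi\fb'$. Adding the two estimates \eqref{dtn} and using the ellipticity of the sum of the two symbols, we get
\begin{equation}\label{metricgain}
|\Pi(\fb\cdot U_-)|_1\lesssim\gamma\cE+|\xi|_0 .
\end{equation}
From now on, $\lambda_\pm$ are the boundary values of the symbols for the fluid component.

\smallskip
\noindent\underline{Step 3: the surface waves}.
Define
\[
|f|_X=|(\omega^{1/2})^wf|_0,\qquad |f|_Y=|(k\omega^{-1/2})^wf|_0,\qquad |f|_{X'}=|(\omega^{-1/2})^wf|_0 .
\]
By \eqref{mapping}, operators of order zero are bounded in these norms, and
\begin{equation}\label{XY}
\begin{gathered}
|f|_{1/4}\lesssim|f|_X\lesssim|f|_{1/2}\lesssim|f|_Y\lesssim|f|_1,\qquad |\beta f|_Y\lesssim|f|_X,\\
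|\Lambda f|_{X'}\lesssim|f|_Y,\qquad |f|_{X'}\lesssim\gamma^{-1/2}|f|_X,\qquad |\ip{f}{\tilde f}|\lesssim|f|_X|\tilde f|_{X'} .
\end{gathered}
\end{equation}

The commutator $[\Pi,\beta]q_+$ is not controlled in $Y$, so we remove it first. Its leading symbol is supported where $|\gamma+i\tau|\gtrsim k$. Thus
\[
\varsigma=\sum_a(-i\p_a\beta)\Bigl(\frac{\p_{\Xi_a}\varpi}{\gamma+i\tau}\Bigr)(D)\,q_+
\]
satisfies
\begin{equation}\label{corr}
|\varsigma|_{3/2}+|\p_\gamma\varsigma-[\Pi,\beta]q_+|_{3/2}\lesssim|q_+|_{-1/2}\lesssim\cE .
\end{equation}
Set
\[
Z_1=\Pi\xi,\qquad Z_2=\Pi\psi_-+\varsigma,\qquad |Z|_*=|Z_1|_X+|Z_2|_Y .
\]
We write $O_X$ and $O_Y$ for terms whose $X$ or $Y$ norm is $\lesssim\gamma\cE+|Z|_*$. By \eqref{outside}, $\xi=O_X$.

At a phase boundary, \eqref{c} gives
\[
\Pi\psi_+=Z_2+\beta Z_1+([\Pi,\beta]+\Pi\mathsf R)\xi+\Pi(\e\cdot f_1)-\varsigma .
\]
Applying $\lambda_+^w$ to the last three terms produces an $O_X$ term. Hence, by \eqref{dtn},
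\begin{equation}\label{qpm}
\Pi q_-=\lambda_-^wZ_2+O_X,\qquad \Pi q_+=\lambda_+^wZ_2+(\beta\lambda_+)^wZ_1+O_X .
\end{equation}
This also holds in the vacuum case, where $\lambda_+=0$.

Now apply $\Pi$ to \eqref{e}. The terms $\Pi f_3$, $[\Pi,\fa]\xi$, $[\Pi,\mathsf R]q_+$ and $\Pi(\fb\cdot U_-)$ have $|\cdot|_1$ norm $\lesssim\gamma\cE+|Z|_*$, by \eqref{traces} and \eqref{metricgain}. Moreover, $\mathsf R\Pi q_+=O_Y$ by \eqref{qpm} and \eqref{XY}. Using \eqref{corr}, we obtain
\[
\p_\gamma Z_2=-\beta\Pi q_+-\fa Z_1+O_Y .
\]
The fluid component of \eqref{d} gives $\p_\gamma Z_1=\Pi q_++\Pi q_-+O_X$. We substitute \eqref{qpm} into both equations, noting that $\beta O_X=O_Y$. By the composition rule (W.1) of Appendix \ref{app:symb},
\begin{equation}\label{Zsys}
\p_\gamma Z=M^wZ+(O_X,O_Y)^{\mathrm{tr}},
\end{equation}
with $M$ given by \eqref{Mdef}.

Let $\mathsf H$ be as in Lemma \ref{symm}. Integration by parts in $t$ shows that
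\[
2\operatorname{Re}\ip{\mathsf H^wZ}{\p_\gamma Z}=2\gamma\ip{\mathsf H^wZ}{Z}-\ip{(\mathsf H')^wZ}{Z}.
\]
Since $WMW^{-1}\in S(\omega)$, the operator $\mathsf H^wM^w-(\mathsf HM)^w$ has a symbol in $WS(1)W$. So \eqref{Zsys} yields
\[
2\gamma\ip{\mathsf H^wZ}{Z}\le\ip{(\mathsf H'+\mathsf HM+M^{\mathrm{tr}}\mathsf H)^wZ}{Z}+C(\gamma\cE+|Z|_*)|Z|_* .
\]
The symbol on the right lies in $WS(\omega)W$ and satisfies \eqref{Hineq}. By \eqref{garding}, the first term on the right is at most $C|Z|_*^2$.

Next, choose $c_0>0$ with $\mathsf H\ge c_0W^2$. Since $\gamma^{1/2}\le\omega$, the non-negative symbol $\gamma^{1/2}(\mathsf H-c_0W^2)$ also lies in $WS(\omega)W$. Another application of \eqref{garding} gives $\ip{\mathsf H^wZ}{Z}\gtrsim|Z|_*^2$. We conclude that $|Z|_*\lesssim\cE$. By \eqref{outside}, \eqref{XY} and \eqref{qpm}, it follows that
\begin{equation}\label{hidden}
|\xi|_X\lesssim\cE,\qquad |\xi|_0\lesssim\gamma^{-1/4}\cE,\qquad |\Pi q_+|_{X'}\lesssim\gamma^{1/2}\cE .
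\end{equation}

\smallskip
\noindent\underline{Step 4: the energy identity}.
Multiply \eqref{a} by $\p_\gamma U_\pm$ and integrate over $\R^4_+$. By (L.1) and \eqref{b}, the usual computation gives
\[
\gamma\|U\|_1^2\lesssim\|U\|_1^2+\cS\cE+|I|,\qquad I=\ip{n_+}{\p_\gamma U_+}+\ip{n_-}{\p_\gamma U_-}.
\]
By \eqref{c} and \eqref{d},
\begin{align*}
I={}&\ip{\p_\gamma\xi}{\p_\gamma\psi_-+\beta q_+}+\ip{q_+}{\beta'\xi}\\
&+\ip{q_+}{\p_\gamma\mathsf R\xi}-\ip{\xi\fb'}{\p_\gamma U_-}+\ip{f_2}{\p_\gamma U_-}+\ip{n_+}{\p_\gamma f_1}.
\end{align*}
The second line is $O(\cE^2+\cS\cE)$ by \eqref{traces}. For its second term, we first move $\p_\gamma$ onto $\xi\fb'$. By \eqref{e}, the first term of $I$ equals
\[
\ip{\p_\gamma\xi}{f_3-\mathsf Rq_+-\fb\cdot U_-}-\ip{\p_\gamma\xi}{\fa\xi}=O\bigl(\cS\cE+\cE^2+\gamma|\xi|_0^2\bigr).
\]
Finally, by \eqref{outside}, \eqref{XY} and \eqref{hidden},
\[
|\ip{q_+}{\beta'\xi}|\lesssim|\Pi q_+|_{X'}|\xi|_X+|q_+|_{-1/2}\,|(1-\Pi)(\beta'\xi)|_{1/2}\lesssim\gamma^{1/2}\cE^2 .
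\]
Altogether, $\gamma\cE^2\lesssim\cS\cE+\gamma^{1/2}\cE^2$, and so $\gamma\cE\lesssim\cS$. Since $\cN\lesssim\cE$ by \eqref{traces} and \eqref{hidden}, the proof is complete.
\end{proof}

\subsection{Higher order estimates}
Suppose that $e^{-\gamma t}(U,\xi)\in H^\infty$. Let $n_\pm$ be given by \eqref{Lform}, and let $\ff=\mathbb L(U,\xi)$. For $s\in2\mathbb Z$, denote by $\cN_s$ the norm $\cN$ of $\Lambda^se^{-\gamma t}(U,n,\xi)$, and by $\cS_s$ the norm $\cS$ of $\Lambda^se^{-\gamma t}\ff$, with $f_0=0$.

\begin{prop}\label{higher}
For each $s\in2\mathbb Z$, we have $\cN_s\lesssim\cS_s$ when $\gamma$ is large. Furthermore, there is an integer $d_0$ such that, for $s\ge2$,
\begin{equation}\label{tametan}
\cN_s\le C_s\bigl(\cS_s+\|\bc\|_{C^{s+2}}\cS_2\bigr)\qquad\text{for }\gamma\ge\gamma_s,
\end{equation}
where $C_s$ and $\gamma_s$ depend only on $s$, $\delta$ and $\|\bc\|_{C^{d_0}}$.
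\end{prop}

\begin{proof}
We suppress the factor $e^{-\gamma t}$. For a coefficient $\mathsf c$, the operators
\[
\mathsf C_0=\Lambda^s\mathsf c,\qquad \mathsf C_1=[\Lambda^s,\mathsf c],\qquad \mathsf C_2=[\Lambda^s,\mathsf c]+s\sum_a(\p_a\mathsf c)\p_a\Lambda^{s-2}
\]
have orders $s$, $s-1$ and $s-2$. We apply $\Lambda^s$ to the system, after dividing \eqref{L0} by $A_\pm^{33}$ so that no commutator contains $\p_z^2U$. Then $\Lambda^s(U,n,\xi)$ solves \eqref{a}--\eqref{e} with $r^a=-s\,\p_a\beta$. Apart from $\Lambda^s\ff$, the sources consist of the following terms.
\begin{itemize}
\item In \eqref{a}: $\mathsf C_1\p_a^\gamma\p_\nu^\gamma U$, $\mathsf C_0\p^\gamma_\nu U$, $\mathsf C_0U$ and $\mathsf C_0F$, multiplied by $A^{33}_\pm$.
\item In \eqref{b}: $\mathsf C_1\p^\gamma_\nu U$ and $\mathsf C_0U$.
\item In \eqref{c}: $\mathsf C_2\xi$. In \eqref{d}: $\mathsf C_1\xi$.
\item In \eqref{e}: $\mathsf C_2q_+$, $\mathsf C_1\xi$ and $\mathsf C_1U_-$.
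\end{itemize}
Counting orders, each has $\cS$ norm $\lesssim\cN_s+\cS_s$. Proposition \ref{basic} gives $\gamma\cN_s\lesssim\cN_s+\cS_s$, which proves the first claim.

For $s\ge2$, the operator $\Lambda^s$ is differential. In the Leibniz expansion of $\Lambda^s(\mathsf cf)$, the terms with $i$ derivatives on $\mathsf c$ have $|\cdot|_\sigma$ norm at most $C_s\|\mathsf c\|_{C^{i+2}}|f|_{s+\sigma-i}$, for $0\le\sigma\le2$. Interpolating in $i$, we get
\[
|\mathsf C_lf|_\sigma\le C_s\bigl(\|\mathsf c\|_{C^{l+2}}|f|_{s+\sigma-l}+\|\mathsf c\|_{C^{s+2}}|f|_\sigma\bigr),\qquad l=0,1,2 .
\]
In the list above, all the low norms $|f|_\sigma$ that occur are bounded by $\cN_2+\cS_2$. Hence
\[
\gamma\cN_s\le C_s\bigl(\cS_s+\cN_s+\|\bc\|_{C^{s+2}}(\cN_2+\cS_2)\bigr).
\]
Taking first $s=2$ and then general $s$, we obtain \eqref{tametan}.
\end{proof}

\subsection{Existence and uniqueness}

\begin{thm}\label{linthm}
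There is an integer $d$ with the following property. Assume (L.1)--(L.3), and let $\mathcal K\subset\overline{\R^4_+}$ be compact.
\begin{enumerate}[(i)]
\item If $\ff$ is smooth, is supported in $\mathcal K$ and vanishes for $t\le t_1$, then $\mathbb L(U,\xi)=\ff$ has a smooth solution that vanishes for $t\le t_1$ and satisfies
\[
\|(U,\xi)\|_{C^s(\mathcal K)}\le C_s\bigl(\|\ff\|_{C^{s+d}}+\|\bc\|_{C^{s+d}}\|\ff\|_{C^d}\bigr),\qquad s\ge0 .
\]
\item If $(U,\xi)$ is smooth on $\{t\le T\}$ and supported in $\mathcal K$, then
\[
\|(U,\xi)\|_{C^0(t\le T)}\le C_0\|\mathbb L(U,\xi)\|_{C^d(t\le T)} .
\]
\end{enumerate}
The constants $C_s$ depend only on $s$, $\delta$, $\mathcal K$, the ball in (L.3) and $\|\bc\|_{C^d}$.
\end{thm}

\begin{proof}
\underline{Existence}.
Let $\mathbb L^*$ be the system obtained by replacing $(B^\mu,C^\mu,D)$ with the transposes of $(C^\mu,B^\mu,D)$ and exchanging $\fb$ with $\fb'$. We mark its unknowns and sources with a star. Integration by parts gives Green's formula
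\begin{multline}\label{green}
\sum_\pm\int_{\R^4_+}F_\pm\cdot U^*_\pm+\int_{\R^3}\bigl(f_2\cdot U_-^*+f_3\xi^*-f_1\cdot n_+^*\bigr)\\
=\sum_\pm\int_{\R^4_+}U_\pm\cdot F_\pm^*+\int_{\R^3}\bigl(U_-\cdot f_2^*+\xi f_3^*-n_+\cdot f_1^*\bigr).
\end{multline}
Under $(t,\xi^*)\mapsto(-t,-\xi^*)$, the system $\mathbb L^*$ goes into a system of our class. So Proposition \ref{higher} applies to it, with the weight $e^{\gamma t}$.

Fix a large even $s$. For the given $\ff$ and large $\gamma$, the left side of \eqref{green} is bounded by $C\cN^*_{-s}$, and hence by $C\cS^*_{-s}$. The Hahn--Banach theorem provides $U_\pm$ with $\Lambda^se^{-\gamma t}U_\pm\in L^2$, and functions $\hat U,\hat n,\xi\in e^{\gamma t}H^{s-3/2}(\R^3)$. They satisfy \eqref{green} for all test functions, with $\hat U$ and $\hat n$ in place of the boundary values $U_-$ and $n_+$.

In particular, $\mathcal L_\pm U_\pm=F_\pm$. Since the boundary is non-characteristic, it follows that $U_\pm\in e^{\gamma t}H^s(\R^4_+)$; see \cite[Theorem B.2.9]{Ho}. We now subtract Green's formula for $(U,\xi)$ itself. The boundary functions $U^*_-$, $\xi^*$, $n_+^*$, $f_1^*$ and $f_2^*$ can be prescribed independently. Hence \eqref{L1}--\eqref{L3} hold.

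\smallskip
\noindent\underline{Causality and smoothness}.
For large $|t|$, in the coordinates used before $V$ was straightened by its flow, the system is homogeneous and has constant coefficients, by (L.3). There it conserves the energy
\[
\sum_\pm\int\Bigl(-\p_tU_\pm\cdot A_\pm^{00}\p_tU_\pm+\sum_{i,l=1}^3\p_iU_\pm\cdot A_\pm^{il}\p_lU_\pm\Bigr)\,dy\,dz+\int\xi^2\,dy .
\]
Our solution decays as $t\to-\infty$, so it vanishes in the distant past. It therefore lies in $e^{\gamma t}H^{s-2}$ for all larger $\gamma$. By density, the estimate $\cN_2\lesssim\cS_2$ applies to it, and letting $\gamma\to\infty$ shows that it vanishes for $t\le t_1$.

The same argument shows that solutions in these spaces are unique. Hence the solution does not depend on $s$, and it is smooth. For large positive $t$, we apply the conservation law to its tangential derivatives and recover the normal derivatives from \eqref{L0}. This shows that all its Sobolev norms grow at most polynomially. Thus it belongs to $e^{\gamma t}H^\infty$ for every $\gamma>0$.

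\smallskip
\noindent\underline{Estimates}.
We may now use \eqref{tametan} with $\gamma=\gamma_s$. Normal derivatives are estimated inductively from \eqref{L0}, using the product estimates of Appendix \ref{app:calc}. Sobolev's inequality and the tame bounds for the straightening then give (i).

For (ii), extend $\mathbb L(U,\xi)$ beyond $t=T$ with Seeley's operator, and solve the system with this source by (i). The difference between this solution and any compactly supported extension of $(U,\xi)$ has a source that vanishes for $t\le T$. By causality, the difference vanishes there as well.
\end{proof}

\section{Existence, uniqueness and stability}\label{sec:main}

Before stating the main theorem, we fix some terminology.
\begin{itemize}
\item[(i)] Admissible solutions and data are those of Section \ref{sec:flows}. In (E), solutions are understood to be in wave coordinates.
\item[(ii)] The \emph{propagation speed} is the largest coordinate speed of a light ray in (E) and (R), and of a sound ray in (N).
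\item[(iii)] A \emph{cone} of slope $c_*$ is a set $\{(t,\mathbf x): t\ge0,\ |\mathbf x-\mathbf x_0|\le c_*(t_0-t)\}$ with $\mathbf x_0\in\R^3$.
\item[(iv)] Solutions \emph{converge} if they converge in $C^\infty$ on compact sets away from the limiting interface, and the representatives $\bu=(u_\pm,\eta)$ converge in $C^\infty$ near each point of it. Convergence of data is defined in the same way.
\end{itemize}

\begin{thm}\label{main}
The following hold for each of the problems (E), (R) and (N).
\begin{enumerate}[(i)]
\item Admissible data on an open set $\mathcal O\subset\R^3$ generate an admissible solution on a neighbourhood of $\{0\}\times\mathcal O$ in $[0,\infty)\times\mathcal O$.
\item Suppose that two admissible solutions are defined near a cone of slope $c_*$ and have the same data on its base. If the propagation speed of one of them is less than $c_*$, then they agree in the cone.
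\item Let $\bar u$ be an admissible solution on $[0,T_0)\times\R^3$, where $T_0\le\infty$. Suppose that its propagation speed is bounded and that $\Sigma\cap\{t\le T\}$ is compact for each $T<T_0$. Let a sequence of admissible data on $\R^3$ converge to the data of $\bar u$. Then, on any compact subset of $[0,T_0)\times\R^3$, the corresponding solutions exist for all large indices and converge to $\bar u$.
\end{enumerate}
\end{thm}

\begin{proof}
Away from $\Sigma$, the reduced equations are quasi-linear wave equations, for which the corresponding local statements are classical \cite{Ri}. We need three lemmas near $\Sigma$.

\begin{lem}\label{extend}
Suppose that coefficients $\bc$ are given near the origin and satisfy conclusions (i) and (ii) of Lemma \ref{structure} there. Then they agree near the origin with coefficients $\bc^0$ that satisfy (L.1)--(L.3).
\end{lem}

\begin{proof}
The two conclusions are open conditions, so they hold near the origin. Take cutoff functions $0\le\chi_1,\chi_2\le1$ with small supports, such that $\chi_1=1$ near the origin and $\chi_2=1$ near $\operatorname{supp}\chi_1$. Replace $A_\pm$ by $A_\pm(0)+\chi_2(A_\pm-A_\pm(0))$, and treat $V$ likewise. Replace $\fa$ by $\chi_1\fa+1-\chi_1$, and multiply the other coefficients by $\chi_2$. Then (L.1) and (L.3) hold. The new $\fa$ is positive wherever the new $\beta$ and $V^a\p_a\beta$ both vanish, and (L.2) follows by compactness.
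\end{proof}

Note that (L.1)--(L.3) are stable, with $\delta$ halved, under $C^1$-small perturbations supported in a fixed ball. We write
\[
\mathcal B_T=[-r,T]\times[-r,r]^2\times[0,r].
\]

\begin{lem}\label{solve}
Let $\bu^*$ be smooth near the origin, and suppose that $\bc(\bu^*)$ satisfies the hypothesis of Lemma \ref{extend}. Then there are $r,\epsilon_0>0$ and an integer $d_1$ for which the following holds. Let $-r/2\le t_1<T\le r$. Let $\bu^0$ be smooth on $\mathcal B_T$, with $\|\bu^0-\bu^*\|_{C^{d_1}}\le\epsilon_0$ and with $\cF(\bu^0)$ vanishing to infinite order at $t=t_1$. If
\[
\epsilon=\sup_{t_1\le t\le T}|\cF(\bu^0)|
\]
is small enough, then there is a smooth $\bv$ on $\mathcal B_T$, vanishing for $t\le t_1$, such that
\[
\cF(\bu^0+\bv)=0\quad\text{for }t_1\le t\le T,\qquad \|\bv\|_{C^s}\le C_s\epsilon^{4/5}.
\]
The threshold for $\epsilon$ and the constants $C_s$ are uniform in $t_1$ and $T$, and for $\bu^0$ in bounded subsets of $C^\infty$.
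\end{lem}

\begin{proof}
Choose $r$ so that $\bc^0=\bc(\bu^*)$ on $\mathcal B_r$. For smooth $\bv$ that vanish for $t\le t_1$, let $\cG(\bv)$ equal $\cF(\bu^0+\bv)$ for $t\ge t_1$ and $0$ for $t\le t_1$. This is a smooth function. We verify the hypotheses of Lemma \ref{NM}. Conditions (N.1) and (N.3) follow from the estimates of Appendix \ref{app:calc}.

For (N.2), put $\bu=\bu^0+\bv$ and let $\mathsf E$ be Seeley's extension operator for $\mathcal B_T$. If $\epsilon_0$ and $\|\bv\|_{C^{d_1}}$ are small, then the coefficients
\[
\bc^0+\mathsf E\bigl(\bc(\bu)-\bc(\bu^*)\bigr)
\]
satisfy (L.1)--(L.3) uniformly, and they equal $\bc(\bu)$ on $\mathcal B_T$. We use Theorem \ref{linthm} to solve
\[
\mathbb L(U,\xi)=-\mathsf E\,\mathbb T^{-1}\cG(\bv)
\]
with these coefficients, and let $\bw$ be the restriction of $(U_\pm+\xi\p_3u_\pm,\xi)$ to $\mathcal B_T$. Then $\bw$ vanishes for $t\le t_1$. For $d_1$ large enough, it satisfies the first two bounds in (N.2). The third bound is Lemma \ref{linearize}.
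\end{proof}

\begin{lem}\label{locuniq}
Let $\bu$ and $\tilde\bu$ be smooth solutions of $\cF=0$ for $t\ge0$ near the origin, with the same Taylor series at $t=0$. Suppose that $\bc(\bu)$ satisfies the hypothesis of Lemma \ref{extend}. Then $\bu=\tilde\bu$ near the origin.
\end{lem}

\begin{proof}
Extend $\bu$ smoothly and $\bv=\tilde\bu-\bu$ by zero to $t<0$. Let $(U,\xi)$ be the good unknown of $\bv$. By Taylor's formula and Lemma \ref{linearize}, $\mathbb L(U,\xi)$ is a quadratic expression in the derivatives of $\bv$ of order at most three, with smooth coefficients.

We pass to the time coordinate $\tilde t=t+|y|^2+z^2$. This preserves the form of the linear system and the hypothesis of Lemma \ref{extend}. For small $T$, the part of $\operatorname{supp}(U,\xi)$ in $\{\tilde t\le T\}$ is compact and close to the origin, so we may replace the coefficients by $\bc^0$. Taking norms on $\{\tilde t\le T\}$, we obtain from Theorem \ref{linthm}(ii) and interpolation that
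\[
\|\bv\|_{C^0}\le C\|\bv\|_{C^{d+3}}^2\le C\|\bv\|_{C^0}\|\bv\|_{C^{2d+6}},
\]
with $C$ independent of $T$. The last factor tends to zero with $T$. Hence $\bv=0$ on $\{\tilde t\le T\}$ for small $T$.
\end{proof}

\noindent\underline{Uniqueness}.
We prove (ii) for solutions of the reduced equations. For $\epsilon>0$, put
\[
\mathsf t=t+c_*^{-1}\bigl(\epsilon^2+|\mathbf x-\mathbf x_0|^2\bigr)^{1/2}.
\]
For $s<t_0$, the sets $\{\mathsf t\le s,\ t\ge0\}$ are compact subsets of the cone, and they exhaust its interior as $s\to t_0$ and $\epsilon\to0$. Suppose that the solutions agree on $\{\mathsf t<s\}$, and consider a point with $\mathsf t=s$.

If $t=0$ at that point, then the solutions agree near it by Remark \ref{jets} and Lemma \ref{locuniq}, or by the classical theory. If $t>0$, we use $\mathsf t-s$ as time coordinate. Both interfaces are transverse to $\{\mathsf t=s\}$, since their tangent vectors $w$ lie inside the sound cones. So either both pass through the point or neither does. We conclude in the same way, using the last assertion of Lemma \ref{structure}. By compactness, the solutions agree for a larger value of $s$. This proves (ii).

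\smallskip
\noindent\underline{Existence}.
Near a point of $\Sigma_0$, let $\bu^0=\bu^*$ be a formal solution, extended smoothly to $t<0$. By Lemma \ref{structure}, we may apply Lemma \ref{solve} with $t_1=0$. Since $\epsilon\to0$ as $T\to0$, we obtain a local solution of the reduced equations. It is admissible near $t=0$.

We restrict each local solution to a small cone whose slope exceeds its propagation speed. A point in two such cones is the vertex of a cone of the smaller slope that lies in both. By (ii), the local solutions agree on overlaps, and so they patch together.

\smallskip
\noindent\underline{The gauge condition}.
In (E), it remains to show that $\mathcal H_\nu=0$. On each side of $\Sigma$, \eqref{cont} implies that $\nabla^\mu T_{\mu\nu}=0$. Taking the divergence of \eqref{red} gives
\begin{equation}\label{gauge}
\nabla^\mu\nabla_\mu\mathcal H_\nu+R_\nu{}^\mu\mathcal H_\mu=0 .
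\end{equation}
Since $g\in C^1$, the field $\mathcal H_\nu$ is continuous, and so $[\nabla_\mu\mathcal H_\nu]=N_\mu h_\nu$ for some $h_\nu$. For the same reason, $[G_{\mu\nu}]N^\mu=0$, by the Gauss--Codazzi equations. The jump conditions give $[T_{\mu\nu}]N^\mu=0$. Contracting the jump of \eqref{red} with $N^\mu$, we get $\frac12h_\nu=0$.

Thus $\mathcal H_\nu$ is $C^1$ and piecewise smooth, and \eqref{gauge} holds across $\Sigma$. This is a linear wave equation with $C^1$ principal coefficients and bounded lower order coefficients. Its Cauchy data vanish, by the constraints and the initial gauge condition. The standard energy estimate shows that $\mathcal H_\nu=0$ in each cone. This completes the proof of (i).

\smallskip
\noindent\underline{Stability}.
Fix $T<T_0$, and let $c_*$ exceed the propagation speed of $\bar u$. Cover $\Sigma\cap\{t\le T\}$ by finitely many of the boxes of Lemma \ref{solve}, with $\bu^*=\bar\bu$, in such a way that the concentric boxes of half the size still cover it. Choose $h>0$ so small that every cone of slope $c_*$ and height $2h$, based at a time $t_1\le T$, either misses $\Sigma$ or lies well inside one of the boxes, with base above the level $-r/2$.

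Suppose that the assertion holds for compact subsets of $\{t\le t_1\}$. It is the hypothesis when $t_1=0$. By Remark \ref{jets}, the Taylor coefficients of the solutions at $t=t_1$ converge to those of $\bar\bu$ in each box. By Borel's theorem, the map that sends a smooth function to its Taylor series at $t=t_1$ is a continuous surjection of Fr\'echet spaces, and hence is open. We can therefore choose formal solutions $\bu^0$ with these Taylor series that converge to $\bar\bu$ on the whole box. Their residuals $\epsilon$ tend to zero. For large indices, Lemma \ref{solve} gives solutions up to the top of the box, and these converge to $\bar\bu$.

In the cones that miss $\Sigma$, we use classical Cauchy stability. For large indices, the local solutions are admissible and have propagation speed less than $c_*$, so they patch together by (ii). The assertion thus holds on compact subsets of $\{t\le t_1+h\}$, and after finitely many steps on those of $\{t\le T\}$. In (E), the gauge condition propagates as above.
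\end{proof}

We finish with the application to stars. Let $0<\zeta_1<\dots<\zeta_m<\zeta_{m+1}=\infty$. Suppose that $P$ is continuous, vanishes for $\zeta\le\zeta_1$, and agrees on $[\zeta_i,\zeta_{i+1}]$ with a phase $P_i$ defined near that interval. Suppose also that $P'$ jumps upwards at each $\zeta_i$.

Consider a static, spherically symmetric, asymptotically flat star with this equation of state, whose central enthalpy is not one of the $\zeta_i$. Its metric is
\[
-e^{2\nu}dt^2+d\ell^2+r^2g_{S^2},
\]
where $\nu$ and $r$ are piecewise smooth $C^1$ functions of $\ell$. The regular solution of $(e^\nu r^2R_\ell)_\ell=2e^\nu R$ is increasing and $C^2$. Using $R$ as radial variable gives global wave coordinates, in which $g\in C^1$ and the speed of light is bounded.

\begin{cor}\label{star}
Fix such a star and a compact set $[0,T]\times B$, where $T$ is arbitrary and the ball $B$ contains the star in its interior. All admissible data that are close enough to the static data generate a solution on this set that is close to the static one. It solves \eqref{EE} in the sense of distributions, with the single equation of state $p=P(\zeta)$.
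\end{cor}

\begin{proof}
In the static star, $j=0$, and the Tolman--Oppenheimer--Volkoff equation gives $d\zeta/d\ell<0$ away from the centre. So the star is admissible, and Theorem \ref{main}(iii) applies. It remains to check that $\zeta\in[\zeta_i,\zeta_{i+1}]$ in the region occupied by the phase $P_i$.

On a phase boundary near the level $\zeta_i$, we have $[\zeta^2+j^2\upsilon^2]=0$, because $w$ is continuous. Also $[p+j^2\upsilon]=0$. For small $j$, the implicit function theorem gives
\[
\zeta_\pm-\zeta_i=\frac{j^2\,\upsilon_\pm(\upsilon_\mp-\upsilon_\pm)}{2\zeta_i}+O(j^4).
\]
Hence $\zeta_+\le\zeta_i\le\zeta_-$. On the vacuum boundary, $\zeta_-=\zeta_1$. Near each interface, $\zeta$ remains strictly decreasing in the radial direction, and elsewhere it remains in the open interval $(\zeta_i,\zeta_{i+1})$. The claim follows.
\end{proof}

\begin{rem}
There are many admissible data without symmetry near a static star. Keep $\phi=0$, the lapse and the shift, and keep the second fundamental form equal to zero. Add to the spatial metric any small perturbation that is supported in the fluid and vanishes to infinite order at $\Sigma_0$. The momentum constraint then holds trivially. The Hamiltonian constraint determines $\zeta$, because the energy density $\zeta P'-P$ is strictly increasing in each phase. The conditions $\mathcal H_\nu=0$ determine $\p_tg_{0\nu}$. None of the Taylor coefficients at $\Sigma_0$ change, so the data are admissible. Corollary \ref{star} follows the resulting waves through arbitrarily many encounters with the interfaces, provided that their amplitude is small enough.
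\end{rem}

\appendix

\section{Calculus inequalities}\label{app:calc}

The Fourier transform and the fundamental theorem of calculus give
\begin{equation}\label{trace}
\bigl|U|_{z=0}\bigr|_{1/2}^2\le2\|\Lambda U\|\,\|\p_zU\| .
\end{equation}
On boxes, half-spaces and quadrants, we use the interpolation inequality
\[
\|f\|_{C^s}\lesssim\|f\|_{C^0}^{1-s/s'}\|f\|_{C^{s'}}^{s/s'},\qquad 0\le s\le s',
\]
and its analogue for Sobolev norms. They imply the standard tame estimates; see \cite[Part II]{Ha}. The first is
\[
\|\mathsf cf\|_s\lesssim\|\mathsf c\|_{C^0}\|f\|_s+\|\mathsf c\|_{C^s}\|f\|_0
\]
in both the $C^s$ and the $H^s$ scale. The others state that smooth functions of $f$, compositions, inverse diffeomorphisms and flows over bounded time intervals have $C^s$ norms that grow at most linearly in the $C^s$ norms of their arguments, when the $C^1$ norms are bounded.

Seeley's operator \cite{Se}, applied in each variable and followed by a fixed cutoff, extends functions from $\mathcal B_T$. It is bounded on every $C^s$, uniformly for $-r/2\le T\le r$, and it preserves vanishing for $t\le t_1$ if $-r/2\le t_1<T$. Let $\mathsf S_\vartheta$ denote this extension, followed by convolution at scale $\vartheta^{-1}$ with a mollifier supported in $\{t\ge0\}$, followed by restriction. Then $\mathsf S_\vartheta$ also preserves vanishing for $t\le t_1$, and for $\vartheta\ge1$,
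\begin{equation}\label{smooth}
\|\mathsf S_\vartheta f\|_{C^{s+l}}\lesssim\vartheta^l\|f\|_{C^s},\qquad \|f-\mathsf S_\vartheta f\|_{C^2}\lesssim\vartheta^{-1}\|f\|_{C^3}.
\end{equation}

\section{Symbols}\label{app:symb}

The classes $S(\mathsf m)$ are those associated with the metric $\varphi^{-2}|dx|^2+k^{-2}|d\Xi|^2$. Its symplectic dual is $k^2|dx|^2+\varphi^2|d\Xi|^2$, and its Planck function is $\omega^{-1}\le1$. We check that it is admissible in the sense of \cite[\S18.5]{Ho}, uniformly in $\gamma$.

Let a tilde denote evaluation at a second point. Slow variation follows from
\[
|k-\tilde k|\le|\Xi-\tilde\Xi|,\qquad |\beta-\tilde\beta|\lesssim|x-\tilde x| .
\]
For temperance, put $\Delta=1+k|x-\tilde x|+\varphi|\Xi-\tilde\Xi|$. Since $\varphi\ge k^{-1/2}$, we have $|k-\tilde k|\le k^{1/2}\Delta$. Therefore $\tilde k\le2k\Delta$ and $k\le3\tilde k\Delta^2$. Also $|\beta-\tilde\beta|\lesssim k^{-1/2}\Delta$, which gives $\tilde\varphi\lesssim\varphi\Delta$ and $\varphi\lesssim\tilde\varphi\Delta^{3/2}$. So the metric is temperate, and every product $\mathsf m$ of real powers of $k$ and $\omega$ is an admissible weight. Since $\omega^2=k+\beta^2k^2\in S(\omega^2)$, each such weight satisfies $\mathsf m\in S(\mathsf m)$.

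We use Theorems 18.5.4, 18.6.3 and 18.6.14 of \cite{Ho}, which state the following.
\begin{enumerate}
\item[(W.1)] If $\mathsf s_i\in S(\mathsf m_i)$, then $\mathsf s_1^w\mathsf s_2^w-(\mathsf s_1\mathsf s_2)^w$ has a symbol in $S(\mathsf m_1\mathsf m_2/\omega)$.
\item[(W.2)] If $\mathsf s\in S(1)$, then $\mathsf s^w$ is bounded on $L^2$.
\item[(W.3)] If $\mathsf s\in S(\omega)$ takes values in the non-negative Hermitian matrices, then $\ip{\mathsf s^wf}{f}\ge-C|f|_0^2$.
\end{enumerate}
Each bound involves only finitely many seminorms.

By (W.1), $(1/\mathsf m)^w\mathsf m^w=1-\mathsf r^w$ with $\mathsf r\in S(\omega^{-1})$. Iterating, we get
\[
1=\hat{\mathsf m}^w\mathsf m^w+(\mathsf r^w)^l,\qquad \hat{\mathsf m}\in S(1/\mathsf m),
\]
where the last term has a symbol in $S(k^{-l/2})$. Choose $s$ with $k^{-s}\lesssim\mathsf m$. For large $\gamma$, the last term can be absorbed, and we obtain $|f|_{-s}\lesssim|\mathsf m^wf|_0$. Using the identity once more, with $l$ large, we find that
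\begin{equation}\label{mapping}
|\mathsf s^wf|_0\lesssim|\mathsf m^wf|_0\qquad\text{for all }\mathsf s\in S(\mathsf m).
\end{equation}
In the same way, $|\ip{\mathsf s^wf}{\tilde f}|\lesssim|\mathsf m_1^wf|_0\,|\mathsf m_2^w\tilde f|_0$ for $\mathsf s\in S(\mathsf m_1\mathsf m_2)$.

Finally, let $\mathsf s\in WS(\omega)W$ be non-negative. By (W.1), the operators $\mathsf s^w$ and $W^w(W^{-1}\mathsf sW^{-1})^wW^w$ differ by one with a symbol in $WS(1)W$. So (W.3) gives
\begin{equation}\label{garding}
\ip{\mathsf s^wZ}{Z}\ge-C|W^wZ|_0^2 .
\end{equation}

\section{An iteration lemma}\label{app:NM}

The following is a version of the Nash--Moser theorem with quadratic error; compare \cite[Part III]{Ha}. All functions are smooth on $\mathcal B_T$, or on its face $z=0$, and vanish for $t\le t_1$.

\begin{lem}\label{NM}
Suppose that $d_1\ge2$, and that a map $\cG$ satisfies the following for all $s\ge0$ whenever $\|\bv\|_{C^{d_1}}\le\epsilon_0$.
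\begin{enumerate}
\item[(N.1)] $\|\cG(\bv)\|_{C^s}\le C_s(1+\|\bv\|_{C^{s+d_1}})$.
\item[(N.2)] There is a $\bw=\bw(\bv)$ such that
\begin{gather*}
\|\bw\|_{C^s}\le C_s(1+\|\bv\|_{C^{s+d_1}}),\qquad \|\bw\|_{C^0}\le C\|\cG(\bv)\|_{C^{d_1}},\\
\|\cG(\bv)+D\cG(\bv)\bw\|_{C^0}\le C\|\cG(\bv)\|_{C^2}\|\bw\|_{C^2}.
\end{gather*}
\item[(N.3)] For all $\bw$ that are small in $C^2$, we have $\|D\cG(\bv)\bw\|_{C^0}\le C\|\bw\|_{C^2}$ and
\[
\|\cG(\bv+\bw)-\cG(\bv)-D\cG(\bv)\bw\|_{C^0}\le C\|\bw\|_{C^2}^2 .
\]
\end{enumerate}
If $\epsilon=\|\cG(0)\|_{C^0}$ is small enough, in terms of these constants, then $\cG(\bv)=0$ has a solution with $\|\bv\|_{C^s}\le C_s'\epsilon^{4/5}$ for all $s$.
\end{lem}

\begin{proof}
We may assume that $0<\epsilon\le1/2$. Put $\vartheta_0=1/\epsilon$ and $\bv_0=0$, and define
\[
\vartheta_{l+1}=\vartheta_l^{3/2},\qquad \bw_l=\bw(\bv_l),\qquad \bv_{l+1}=\bv_l+\mathsf S_{\vartheta_l}\bw_l .
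\]
We show by induction that $\|\bv_l\|_{C^{d_1}}\le\epsilon_0$ and $\|\cG(\bv_l)\|_{C^0}\le\vartheta_l^{-1}$. Assume that this holds up to the index $l$. By \eqref{smooth} and (N.2),
\[
1+\|\bv_{i+1}\|_{C^{s+d_1}}\le C_s\vartheta_i^{d_1}\bigl(1+\|\bv_i\|_{C^{s+d_1}}\bigr),\qquad i<l .
\]
Now $\prod_{i<l}\vartheta_i\le\vartheta_l^2$, and $C_s^l/\vartheta_l$ is bounded uniformly in $l$ and $\epsilon$. Hence, with new constants,
\[
\|\cG(\bv_l)\|_{C^s}+\|\bw_l\|_{C^s}\le C_s\vartheta_l^{2d_1+1}\qquad\text{for every }s .
\]
The exponent does not depend on $s$. Interpolating with a sufficiently high norm gives
\[
\|\cG(\bv_l)\|_{C^s}\le C_s\vartheta_l^{-9/10}\qquad\text{for every }s .
\]
Then $\|\bw_l\|_{C^0}\le C\vartheta_l^{-9/10}$, and a second interpolation gives $\|\bw_l\|_{C^s}\le C_s\vartheta_l^{-4/5}$. By (N.2), (N.3) and \eqref{smooth},
\[
\|\cG(\bv_{l+1})\|_{C^0}\le C\bigl(\vartheta_l^{-17/10}+\vartheta_l^{-9/5}+\vartheta_l^{-8/5}\bigr)\le\vartheta_l^{-3/2}
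\]
for small $\epsilon$. Moreover, $\|\bv_{l+1}\|_{C^s}\le C_s\sum_{i\le l}\vartheta_i^{-4/5}\le C_s'\epsilon^{4/5}$. This closes the induction. The sequence $\bv_l$ converges in every $C^s$, and its limit is the required solution.
\end{proof}

\end{document}
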